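\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\surj}{\twoheadrightarrow}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\TS}{TS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Prym}{Prym}

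\begin{document}

\title[Tame fundamental groups in characteristic two]{The tame fundamental group determines an affine hyperbolic curve in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $2$. We show that an affine hyperbolic curve over $k$ is determined, as a scheme, by its tame fundamental group. More generally, for two such curves of the same type, the group of the first surjects onto the group of the second if and only if the first curve specializes to the second. This proves the affine case of Tamagawa's weak Isom conjecture and of Yang's weak Hom conjecture in characteristic $2$, in every genus and over every algebraically closed field.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the way in which the tame fundamental group of a curve depends on the curve.

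Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$, and let $U\subset X$ be the complement of $n$ points, called cusps. We say that $U$ has type $(g,n)$, and that it is hyperbolic if $2g-2+n>0$. In characteristic $0$ the fundamental group of $U$ depends only on the type. In characteristic $p>0$, Esnault, Shusterman and Srinivas \cite{ESS22} proved that $\pi_1^t(U)$ is finitely presented, and projective if $n>0$. Their argument is cohomological and does not exhibit the relations. A conjecture of Tamagawa \cite{Tam02} predicts that the relations remember the curve itself.

To be precise, let $M_{g,[n]}$ be the coarse moduli scheme over $\F_p$ of curves of genus $g$ with $n$ unordered points, and let $[U]\in M_{g,[n]}$ be the point defined by $U$. Tamagawa's \emph{weak Isom conjecture} says that the profinite group $\pi_1^t(U)$ determines $[U]$. No Galois action is given. Yang's \emph{weak Hom conjecture} (\cite{Yan20}, \cite{HYZ23}) is the stronger statement that Grothendieck's specialization theorem has a converse. Our main theorem proves it for affine curves when $p=2$.

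\begin{thm}\label{thm:main}
Let $U_1,U_2$ be hyperbolic curves of the same type $(g,n)$, with $n>0$, over algebraically closed fields $k_1,k_2$ of characteristic $2$. The following are equivalent.
\begin{itemize}
\item[(i)] The point $[U_2]$ lies in the closure of $[U_1]$ in $M_{g,[n]}$.
\item[(ii)] There is a continuous surjection $\pi_1^t(U_1)\surj\pi_1^t(U_2)$.
\item[(iii)] Every finite solvable quotient of $\pi_1^t(U_2)$ is a quotient of $\pi_1^t(U_1)$.
\end{itemize}
\end{thm}

Here (i)$\Rightarrow$(ii) is \cite[Expos\'e XIII]{SGA1} and (ii)$\Rightarrow$(iii) is clear. The new implication says that every irreducible closed subset of $M_{g,[n]}$ is cut out by conditions of the form ``there is no connected tame cover with group $G$''.

\begin{thm}\label{thm:isom}
Let $U_1,U_2$ be smooth connected curves over an algebraically closed field $k$ of characteristic $2$, with $U_1$ affine and hyperbolic. Then $\pi_1^t(U_1)\cong\pi_1^t(U_2)$ if and only if $U_1\cong U_2$ as schemes.
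\end{thm}

The earlier results on these conjectures concern closed points of $M_{g,[n]}$, that is, curves defined over $\bar\F_p$. For these, the Isom conjecture in genus $0$ is due to Tamagawa \cite{Tam03} and the Hom conjecture in genus $0$ to Yang \cite{Yan20}, see also \cite{HYZ23}. For the type $(1,1)$ see \cite{Sar20} and the introduction of \cite{Yan20}. In general, only finitely many closed points have a given group, by work of Raynaud, Pop--Sa\"idi and Tamagawa, see \cite{Tam04}. Theorem~\ref{thm:main} has no restriction on the genus or on the field of definition. We do not obtain the conjectures for odd $p$ or for projective curves, see Section~\ref{sec:rmk}.

\medskip

We now describe the proof. Following Raynaud \cite{Ray82} and Tamagawa \cite{Tam03}, the group detects whether a certain line bundle, attached to a tame character, lies on a theta divisor. This line bundle involves a \emph{root} of a divisor supported on the cusps. Over a transcendental field such roots are hard to control.

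In Section~\ref{sec:heis} we remove the root. We tensor a general local system of rank $3$ with a Heisenberg local system of level $3$. A Fourier--Mukai computation shows that the resulting condition depends only on the determinant of the rank $3$ bundle, and this determinant can involve an honest cuspidal divisor. The bundles we use go back to Mukai \cite{Muk81} and Raynaud \cite{Ray82}, who used them in \cite{Ray00} to construct non-ordinary covers. The outcome is an inequality between dimensions of linear systems on corresponding covers of the two curves.

In Section~\ref{sec:two} we apply this inequality on covers of $2$-power degree. These covers encode arbitrary polynomial equations, and we obtain a place from $k_1$ to $k_2$. In Section~\ref{sec:cross} we show that this place matches the values of certain theta quotients on two Jacobians at many torsion points. In Section~\ref{sec:proof} we conclude with N\'eron models and Torelli's theorem.

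\section{Corresponding covers and Hasse--Witt invariants}\label{sec:hw}

Until Section~\ref{sec:proof} we assume (iii) of Theorem~\ref{thm:main}. Let $X_i$ be the compactification of $U_i$, and let $\Pi_i$ be the maximal prosolvable quotient of $\pi_1^t(U_i)$. As $\Pi_1$ is finitely generated, its surjections onto the finite quotients of $\Pi_2$ form an inverse system of nonempty finite sets. So there is a surjection
\[\phi\colon\Pi_1\surj\Pi_2 .\]
The closed points are dense in the closure of $[U_2]$, and $\Pi_2$ surjects onto the group of each of them. So we may and do assume that $k_2=\bar\F_2$.

We use the following theorem, which for isomorphisms goes back to \cite{Tam03}.

\begin{thm}[{\cite[Theorem 0.4]{Yan20}}]
The map $\phi$ sends every inertia subgroup of a cusp onto an inertia subgroup of a cusp, and every such subgroup of $\Pi_2$ arises in this way. The resulting isomorphism $\varprojlim\mu_N(k_1)\to\varprojlim\mu_N(k_2)$ is induced by a field isomorphism between the algebraic closures of $\F_2$ in $k_1$ and $k_2$.
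\end{thm}

Thus $\phi$ gives a bijection of the cusps. The field isomorphism is the same for all cusps, because the only relation among the inertia groups in the abelianization is the diagonal one. We use it to regard $\bar\F_2$ as a subfield of $k_1$.

By a \emph{cover} $C$ we mean an open subgroup $\Pi_C\subset\Pi_2$. Together with $\phi^{-1}(\Pi_C)$, it defines smooth projective curves $C_2\to X_2$ and $C_1\to X_1$, which we call the two \emph{sides}. They have the same ramification, hence the same genus, and their cusps correspond. We have an injection $\phi^*\colon H^1(C_2,\F_2)\to H^1(C_1,\F_2)$. Constructions written without an index are made on both sides. We often omit pullbacks and tensor signs. A sheaf is \emph{acyclic} if all its cohomology vanishes.

A \emph{character} of $C$ is a continuous homomorphism $\lambda\colon\Pi_C\to\bar\F_2^\times$. On either side, consider the $\lambda$-eigenfunctions on the cyclic cover defined by $\lambda$. Their orders at a cusp $y$, measured in the valuation of $C$, form a class in $\Z_{(2)}/\Z$. This class is the \emph{exponent} of $\lambda$ at $y$, and it is the same on both sides. A system of \emph{weights} $w=(w_y)$ is a lift of the exponents to $\Z_{(2)}$. Let $L(\lambda,w)$ be the line bundle on $C$ of eigenfunctions which are regular off the cusps and have order at least $w_y$ at $y$. It has degree $-\sum w_y$. It is multiplicative in $(\lambda,w)$, and compatible with pullback and with norms for \'etale covers, the norm of a character being its composite with the transfer.

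We write $L[\lambda]$ when the weights are chosen in $(-\frac12,\frac12)$. An unramified character $\lambda$ is identified with $L[\lambda]$. On side $2$ these are all the points of odd order of the Jacobian.

Let $F$ be the absolute Frobenius. Then $\kappa=F_*\sO/\sO$ is a line bundle. It is the theta characteristic $\sO(\frac12\operatorname{div}(df))$, for any function $f$ which is not a square. It commutes with \'etale pullback.

\begin{lem}\label{lem:hw}
Let $\lambda$ be a character of $C$. If $\kappa L[\lambda^{2^u}]$ is acyclic on $C_2$ for all $u\ge0$, then the same holds on $C_1$.
\end{lem}

\begin{proof}
Let $L_u=L(\lambda^{2^u},w)$ with weights in $[0,1)$, and let $D_u$ be the sum of the cusps with weight greater than $\frac12$. Then $L_{u+1}=L_u^2(D_u)$. Since $F_*\sO(D_u)/\sO=\kappa(D_u)$, we have exact sequences
\begin{equation}\label{eq:frob}
0\to L_u\to F_*L_{u+1}\to\kappa L[\lambda^{2^u}]\to0 .
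\end{equation}
Let $\tilde C$ be the cyclic cover defined by $\lambda$, and let $\epsilon$ be the idempotent over $\F_2$ attached to $\{\lambda^{2^u}\}$. By \eqref{eq:frob}, acyclicity for all $u$ on side $i$ means that Frobenius is bijective on $\epsilon H^1(\tilde C_i,\sO)$. This means that the inequality
\[\dim\epsilon H^1(\tilde C_i,\F_2)\le\dim\epsilon H^1(\tilde C_i,\sO)\]
is an equality. The right side does not depend on $i$, and $\phi^*$ is injective.
\end{proof}

We choose characters in general position by the following lemma. Part (i) is the counting argument of \cite[\S4.3]{Ray82}.

\begin{lem}\label{lem:count}
Let $A$ be an abelian variety of dimension $a>0$ over $k_2$.
\begin{itemize}
\item[(i)] For a proper closed subset $W\subset A$ there is a constant $c$ such that every translate of $W$ contains at most $cN^{2a-2}$ points of $A[N]$, for all odd $N$.
\item[(ii)] Let $\Omega_0\subset A$ and $\Omega_1\subset A^e$ be dense open subsets. For every large prime $\ell$ there is a subgroup $\Gamma\subset A$ of order $\ell$ with $\Gamma\setminus0\subset\Omega_0$ and $\Gamma^e\cap\Omega_1\ne\emptyset$.
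\end{itemize}
\end{lem}

\begin{proof}
We prove (i). We may take $W$ to be a divisor. Given a translate $W'$, a general complete intersection curve $D$ through $0$, of fixed class, meets $[N]W'$ properly. Then $W'\cap[N]^{-1}D$ is finite of length $N^{2a-2}(W\cdot D)$.

We prove (ii). The multiples of a geometric generic point of $A$ are Zariski dense. So there are integers $n_j$ such that $(n_1x,\dots,n_ex)\in\Omega_1$ for all $x$ in a dense open set, which we may assume to be $\Omega_0$. By (i), at most $c\ell^{2a-1}$ points $x\in A[\ell]$ have $jx\notin\Omega_0$ for some $0<j<\ell$.
\end{proof}

\section{Heisenberg covers and cuspidal divisors}\label{sec:heis}

Call an unramified character $\psi$ of $C$ \emph{admissible} if its order divides $2^m+1$ for some odd $m$, and $\kappa\psi^{2^u}$ is acyclic on $C_2$ for all $u$. The aim of this section is the following inequality.

\begin{prop}\label{prop:ineq}
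Let $C$ be a cover of genus at least $2$, let $\psi$ be admissible on $C$, and let $B$ be a divisor supported on the cusps with coefficients in $\{-1,0,1\}$. Then
\[h^0(C_1,\kappa\psi(B))\le h^0(C_2,\kappa\psi(B)).\]
\end{prop}

In this section $g$ is the genus of $C$. We first work on one side. Let $J=\Pic^0(C)$, with the symmetric theta divisor $\Theta=\{\alpha: h^0(\kappa\alpha)>0\}$. Fix a cusp $y_0$. Let $\sP$ be the Poincar\'e bundle on $C\times J$ which is trivial on $y_0\times J$, and let $p_C,p_J$ be the projections. For a divisor $D=\sum n_yy$ put $\sP_D=\bigotimes(\sP|_{y\times J})^{n_y}\in\Pic^0(J)$. This bundle is trivial if and only if $D\sim(\deg D)y_0$.

\begin{lem}\label{lem:wedge}
Let $E$ be a vector bundle on $C$ with $H^1(E\alpha)=0$ for all $\alpha\in J$, and put $\sW=p_{J*}(E\otimes\sP^{-1})$. Let $D$ be a divisor such that $\sP_{D-Z}$ is nontrivial for every effective divisor $Z$ of degree $d$. Then $\Lambda^d\sW\otimes\sP_D$ is acyclic on $J$.
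\end{lem}

\begin{proof}
We use the classical relation between exterior powers of Picard bundles and symmetric products, in a form valid in every characteristic. Let $C^{(\bullet)}$ be the \v Cech nerve of a covering of $C$ by two affine open sets. Let $\mathcal K^j$ be the direct image on $J$ of $(E\otimes\sP^{-1})|_{C^{(j)}\times J}$. Over an affine open $J'\subset J$, the augmented alternating \v Cech complex of $\sW$ is a bounded exact complex of projective modules. So $\sW\to\mathcal K^\bullet$ is locally a homotopy equivalence of cosimplicial modules, and $\Lambda^d\mathcal K^\bullet$ resolves $\Lambda^d\sW$. It suffices to show that each $\Lambda^d\mathcal K^j\otimes\sP_D$ is acyclic.

Put $R=\sO(C^{(j)}\times J')$, take tensor powers over $\sO(J')$, and write $\TS^d$ for symmetric tensors. For a projective $R$-module $N$, antisymmetrization identifies $\Lambda^dN$ with a $\TS^d(R)$-submodule of $N^{\otimes d}$. If $I$ is an invertible $R$-module, then $\TS^d(I)$ is invertible, and multiplication gives
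\[\TS^d(I)\otimes_{\TS^d(R)}\Lambda^dN\xrightarrow{\ \cong\ }\Lambda^d(I\otimes_RN).\]
Indeed, this is clear after inverting $a^{\otimes d}$ for $a\in R$ such that $I[1/a]$ is free, and these localizations cover $\Spec\TS^d(R)$.

Thus $\Lambda^d\mathcal K^j$ is the direct image from $\Sym^dC^{(j)}\times J$ of $\mathcal G\otimes\mathcal I$. Here $\mathcal G$ is pulled back from the affine scheme $\Sym^dC^{(j)}$, and $\mathcal I$ is a line bundle whose restriction to each fibre $J$ has the form $\sP_{-Z}$. A nontrivial element of $\Pic^0(J)$ is acyclic. We conclude by base change and the projection formula.
\end{proof}

Embed $C$ in $J$ by $y\mapsto\sO(y-y_0)$, so that $\sO(\Theta)|_C=\kappa(y_0)$. Let $\varpi\colon\hat C\to C$ be the pullback of $[3]\colon J\to J$. It is the maximal \'etale abelian cover of exponent $3$, with group $G=J[3]$. Let $M$ be the pullback of $\sO(\Theta)$ under the other projection $\hat C\to J$. Then $M^9=\varpi^*\kappa(y_0)$.

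Fix an intermediate cover $q\colon C'\to C$ of degree $3$, and let $\Prym\subset\Pic^0(C')$ be the identity component of the kernel of the norm. For a line bundle $A$ of degree $-g$ on $C'$ put
\[\sH(A)=\kappa M^3A\ \text{ on }\hat C,\qquad\tau(A)=\kappa^2(y_0)\otimes\Nm(A)\ \text{ on }C.\]
Both have Euler characteristic $0$. Call $A$ \emph{general} if $H^0(C',\kappa A\alpha)=0$ for all $\alpha\in J$. The bundles which are not general form a closed set stable under $J$. As $\deg\kappa A=2g-3$, this set has dimension at most $3g-3$, while $C'$ has genus $3g-2$. So it meets every coset of $\Prym$ in a translate of one fixed proper closed subset of $\Prym$.

\begin{prop}\label{prop:fm}
\begin{itemize}
\item[(i)] If $A$ is general and $\tau(A)$ is acyclic, then $\sH(A)$ is acyclic.
\item[(ii)] For any $A$, if $\sH(A)$ is acyclic, then so is $\tau(A)$.
\end{itemize}
\end{prop}

\begin{proof}
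We prove (i). Put $V=q_*A$, and write $\det V=\Nm A=\sO(D)$. As $A$ is general, $Rp_{J*}(\kappa V\otimes\sP)=\sV[-1]$ for a vector bundle $\sV$ of rank $-\chi(\kappa V)=g$. We have $\det Rp_{J*}(\kappa\otimes\sP)=\sO(-\Theta)$, so additivity gives $\det\sV=\sO(3\Theta)\otimes\sP_{-D}$. Therefore
\[\sV(-3\Theta)=\Lambda^{g-1}\sV^\vee\otimes\sP_{-D},\qquad\sV^\vee=p_{J*}(\kappa V^\vee\otimes\sP^{-1}).\]
If $\sP_{-D-Z}$ were trivial for an effective $Z$ of degree $g-1$, then $\sO(Z)=\sO(-D-y_0)$ would be the Serre dual of $\tau(A)$, which is acyclic. So Lemma~\ref{lem:wedge} shows that $\sV(-3\Theta)$ is acyclic.

Let $\sS=R^gp_{C*}(\sP\otimes\sO(-3\Theta))$ be Raynaud's bundle. Computing the cohomology of $\kappa V\otimes\sP\otimes\sO(-3\Theta)$ by the two projections, we find that $\kappa V\otimes\sS$ is acyclic. The same applies to $V\alpha$ for $\alpha\in J[3]$. Hence $\varpi^*(\kappa V\otimes\sS)$ is acyclic.

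On $\hat C\times J$, the bundle $\sP\otimes\sO(-3\Theta)$ is the product of $M^3$ with the pullback of $\sO(-3\Theta)$ under $(x,\alpha)\mapsto\alpha\pm x$. Thus $\varpi^*\sS$ is a direct sum of copies of $M^3$, as in \cite{Muk81}. Since $A$ is a direct summand of $\varpi^*V$, the bundle $\sH(A)$ is acyclic.

We prove (ii). Acyclicity is open and $\tau$ is constant on the cosets of $\Prym$, so we may assume that $A$ is general. Let $E\subset J$ be the set of $\alpha$ for which $\sH(A\alpha)$ is not acyclic. Let $\Theta'$ be the set of $\alpha$ for which $\tau(A)\alpha$ is not acyclic; it is a translate of $\Theta$. By (i), $E\subset[3]^{-1}\Theta'$. On the other hand, $E$ is the inverse image of the theta divisor of $\hat C$ under a finite map, so it is a nonempty divisor. It is also stable under $J[3]$. As $\Theta'$ is irreducible, $E=[3]^{-1}\Theta'$. So $0\notin E$ implies $0\notin\Theta'$.
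\end{proof}

Next we show that $M^3$ comes from the same character on the two sides. Let $w_0$ be $-g/3$ at the cusps over $y_0$, and $0$ at the other cusps.

\begin{lem}\label{lem:char}
There is a character $\lambda_0$ of $\hat C$ with $\lambda_0^3=1$, admitting $w_0$ as weights, such that on both sides
\[L(\lambda_0,w_0)=M^3\otimes\varpi^*N_0\quad\text{with}\quad N_0^3=\kappa^{-1}((g-1)y_0).\]
\end{lem}

\begin{proof}
Let $N$ be a line bundle on $\hat C$ whose class is $G$-invariant. The lifts to $N$ of elements of $G$ form a central extension of $G$ by $k^\times$. Its commutator pairing is trivial exactly when $N$ comes from $C$. As $G$ has exponent $3$, cubing is a homomorphism on this extension. Its kernel is an extension of $G$ by $\mu_3$, which acts on $N^3$ through $G$. This gives a canonical descent $c(N)\in\Pic(C)$ of $N^3$. The map $c$ is multiplicative, and $c(\varpi^*N_0)=N_0^3$.

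The same construction applies to $\sO(3\Theta)$ and $[3]\colon J\to J$. The result is symmetric and differs from $\sO(\Theta)$ by a $3$-torsion point, so it equals $\sO(\Theta)$. Hence $c(M^3)=\kappa(y_0)$.

Suppose that $(\lambda,w)$ is $G$-invariant. Then $\gamma\in\Pi_C$ acts on the eigenfunctions in $L(\lambda,w)$, with cube $\nu(\gamma)=\lambda(\gamma^3)$. So the commutator pairing of $L(\lambda,w)$ is $\lambda([\gamma,\gamma'])$, and $c(L(\lambda,w))=L(\nu,3w)$.

On side $2$ choose any $N_0$ as in the statement. The cube of $M^3\varpi^*N_0$ is $\varpi^*\sO(gy_0)$. By Kummer theory this bundle is $L(\lambda_0,w_0)$ for a unique character $\lambda_0$, and $\lambda_0^3=1$. By uniqueness $\lambda_0$ is $G$-invariant. Since $c(M^3\varpi^*N_0)=\sO(gy_0)=L(1,3w_0)$, its character $\nu$ is trivial.

The commutator pairing of $M^3$ is the Weil pairing \cite[\S23]{Mum70}, which up to a universal sign is dual to the cup product on $H^1(C,\Z/3)$. The map $\phi$ respects this pairing. Indeed, up to a universal sign, the canonical generator of $H^2(C,\mu_3)$ is the class of the central extension of the pro-$3$ fundamental group of $C$ by $\mu_3$ given by the inertia at $y_0$.

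So on side $1$ the bundles $L(\lambda_0,w_0)$ and $M^3$ also have the same commutator pairing, and their quotient is some $\varpi^*N_0$. Applying $c$ gives $\sO(gy_0)=\kappa(y_0)N_0^3$.
\end{proof}

\begin{claim}\label{claim:minor}
Let $\psi$ be admissible, and let $D=\sum D_yy$ be supported on the cusps, with $D_y\in\{-1,0,1\}$. If $\kappa\psi(D)$ is acyclic on $C_2$, then it is acyclic on $C_1$.
\end{claim}

\begin{proof}
Take a large odd $m$ such that $Q=2^m+1$ kills $\psi$. Then $3\mid Q$ and $(-2)^m\equiv1\bmod Q$. To the three cusps $z$ of $C'$ over $y$ assign the numbers
\[(t_z)=-\frac{D_y}{Q}\,(2^{m-1},\,2^{m-1},\,-2^m).\]
Write $\langle t\rangle\in(-\frac12,\frac12)$ for the representative of $t$ modulo $\Z$. The triple $(2^{m-1},2^{m-1},-2^m)$ is congruent modulo $Q$ to $(2^{m-1},2^{m-1},1)$, whose sum is $Q$. For $0<u<m$, its product with $(-2)^u$ is congruent to $((-2)^{u-1},(-2)^{u-1},(-2)^u)$, whose sum is $0$. All these entries are less than $Q/2$ in absolute value. Hence
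\begin{equation}\label{eq:carry}
\sum_{z\mapsto y}\langle(-2)^ut_z\rangle=
\begin{cases}-D_y&\text{if }m\mid u,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

The numbers $t_z-w_0(z)$ lie in $\frac1Q\Z$, and their sum over each fibre is an integer. So they are the exponents of a character $\zeta$ of $C'$, killed by $Q$, whose norm is unramified. After multiplying by an unramified character of $C$, we have $\Nm\zeta=\psi$ and $\zeta^{3Q}=1$. Put
\[\lambda=\lambda_0\cdot\zeta|_{\hat C},\qquad A_u=q^*N_0\otimes L\big(\zeta^{(-2)^u},\,\langle(-2)^ut\rangle-w_0\big).\]
Since $-2\equiv1\bmod3$, Lemma~\ref{lem:char} and \eqref{eq:carry} give on both sides
\[\kappa L[\lambda^{(-2)^u}]=\sH(A_u),\qquad
\tau(A_u)=\begin{cases}\kappa\psi(D)&\text{if }m\mid u,\\ \kappa\psi^{(-2)^u}&\text{otherwise.}\end{cases}\]

We may still multiply $\zeta$ by any $\xi\in\Prym[Q]$ on side $2$. This multiplies $A_u$ by $\xi^{(-2)^u}$, and $A_u$ depends only on $u$ modulo $3m$. By Lemma~\ref{lem:count}~(i), the proportion of $\xi$ for which some $A_u$ is not general is at most $3mc/Q^2$. As $m$ is large, we may assume that all $A_u$ are general on side $2$.

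All $\tau(A_u)$ are acyclic on side $2$, by assumption and Serre duality. By Proposition~\ref{prop:fm}~(i) and Serre duality again, all $\kappa L[\lambda^{2^u}]$ are acyclic on $\hat C_2$. By Lemma~\ref{lem:hw}, $\sH(A_0)$ is acyclic on $\hat C_1$. We apply Proposition~\ref{prop:fm}~(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ineq}]
Write $B=B_+-B_-$ with $B_\pm$ reduced and disjoint. The bundle $\kappa\psi$ is acyclic on both sides. So $H^0(\kappa\psi(B_+))$ has a basis of sections, each with one simple pole. Evaluation at $B_-$ gives a matrix whose kernel is $H^0(\kappa\psi(B))$. Its minor indexed by $D_\pm\subset B_\pm$ is nonzero exactly when $\kappa\psi(D_+-D_-)$ is acyclic. By Claim~\ref{claim:minor}, the rank on side $1$ is at least the rank on side $2$.
\end{proof}

\section{Covers of $2$-power degree}\label{sec:two}

The aim of this section is to turn Proposition~\ref{prop:ineq} into a place from $k_1$ to $k_2$.

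\begin{lem}\label{lem:cup}
Let $L$ be a line bundle with $H^0(L)=ks$ on a smooth projective curve in characteristic $2$. Consider a connected \'etale Galois cover whose group $P$ is a $2$-group. Then $h^0(L)=1$ on the cover if and only if cup product with $s$ is an injection $H^1(P,k)\to H^1(L)$.
\end{lem}

\begin{proof}
Let $V\supset ks$ be the space of sections on the cover, so that $V^P=ks$. The cup product is the composite $H^1(P,ks)\to H^1(P,V)\hookrightarrow H^1(L)$. Its kernel is $(V/ks)^P$, which vanishes if and only if $V=ks$.
\end{proof}

An admissible character stays admissible on such a cover, because the direct image of the structure sheaf is an iterated extension of trivial bundles. Now let $L=\kappa\psi(B)$ be as in Proposition~\ref{prop:ineq}, with $h^0(L)=1$ on both sides, and let $T\subset H^1(C_2,\F_2)$ be a subspace. Lemma~\ref{lem:cup} and Proposition~\ref{prop:ineq}, applied to the cover defined by $T$, give
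\begin{equation}\label{eq:star}
T\otimes k_2\hookrightarrow H^1(C_2,L)\quad\Longrightarrow\quad T\otimes k_1\hookrightarrow H^1(C_1,L).
\end{equation}

For a cyclic \'etale cover $Z'\to Z$ of odd degree, the \emph{new part} of a cohomology group of $Z'$ is the canonical complement of the invariants.

\begin{prop}\label{prop:place}
Let $L=\kappa\psi(B)$ on a cover $Z$ be as in Proposition~\ref{prop:ineq}, with $\deg L>0$. Let $Z'\to Z$ be cyclic \'etale of odd degree greater than $1$, and put $H=H^1(Z'_2,\F_2)^{\rm new}$. Assume that
\begin{itemize}
\item[(a)] $\psi$ is admissible on $Z'$, $h^0(Z_1,L)\ge1$ and $h^0(Z_2',L)=1$;
\item[(b)] $H\otimes k_2=H^1(Z_2',\sO)^{\rm new}$;
\item[(c)] the cup product $H^1(Z_2,\F_2)\otimes k_2\to H^1(Z_2,L)$ has rank at least $2$.
\end{itemize}
Let $N_i$ be the kernel of $H\otimes k_i\to H^1(Z_i',L)^{\rm new}$. Then there is a place from $k_1$ to $k_2$ under which $N_1$ reduces to $N_2$.
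\end{prop}

\begin{proof}
By (a) and Proposition~\ref{prop:ineq}, $h^0(L)=1$ on $Z_i$ and on $Z_i'$. In particular the cup products are defined. The maps defining the $N_i$ have targets of the same dimension, and the one for $i=2$ is surjective by (b). Write $H=H'\oplus H''$, where $H'\otimes k_2$ maps isomorphically to the target. By \eqref{eq:star} so does $H'\otimes k_1$. After choosing bases,
\[N_i=\{(u,v)\in(H'\oplus H'')\otimes k_i: u=c_iv\}\]
for a matrix $c_i$ over $k_i$. We show that a polynomial $\Phi$ over $\F_2$ with $\Phi(c_1)=0$ satisfies $\Phi(c_2)=0$. Then $c_1\mapsto c_2$ defines a ring homomorphism, and any place extending it has the required property.

First we linearize $\Phi$. Consider tuples of vectors $(u^l,v^l)\in H$, subject to the following $\F_2$-linear equations, where $e_b$ is the basis of $H''\neq0$. One vector satisfies $v^0=ze_1$, with $z$ a scalar. Each monomial $c_{a_1b_1}\cdots c_{a_db_d}$ of $\Phi$ has $d$ vectors of its own, subject to
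\[v^1=ze_{b_1},\qquad v^{l+1}=u^l_{a_l}e_{b_{l+1}}\quad(1\le l<d).\]
Finally, the sum over the monomials of the coordinates $u^d_{a_d}$ is zero, where a constant monomial contributes $z$. These equations define a subspace $\bar T\subset H^t$ for some $t$. An element of $(\bar T\otimes k_i)\cap N_i^t$ is determined by $z$, and the only constraint is $\Phi(c_i)z=0$. Thus
\begin{equation}\label{eq:lin}
(\bar T\otimes k_i)\cap N_i^t=0\iff\Phi(c_i)\ne0 .
\end{equation}

Next we realize $H^t$ on a cover. By (c) there is a plane in $H^1(Z_2,\F_2)$ whose span injects into $H^1(Z_2,L)$. The abelianized pro-$2$ fundamental group of $Z_2$ is torsion free, so this plane is $H^1(P,\F_2)$ for an \'etale cover of $Z$ with group $P=(\Z/2^t)^2$. Let $Z''$ be its compositum with $Z'$. By Lemma~\ref{lem:cup} and Proposition~\ref{prop:ineq}, $h^0(Z_i'',L)=1$.

Let $R=\F_2[P]$, with maximal ideal $\fm$. Let $\mathcal N$ be the new part of the direct image of $\F_2$ under $Z'\to Z$. The functors
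\[V\mapsto H^1(Z_2,V\otimes\mathcal N),\qquad V\mapsto H^1(Z_i,V\otimes\mathcal N\otimes L),\]
on finitely generated $R$-modules and $R\otimes k_i$-modules respectively, are exact. Indeed $H^2$ vanishes, and $H^0$ vanishes by d\'evissage from the trivial module. So their values on the regular module are free, and reduce modulo $\fm$ to $H$ and $H^1(Z_i',L)^{\rm new}$. These values are direct summands of $H^1(Z_2'',\F_2)$ and $H^1(Z_i'',L)$.

Identify the first of them with $R\otimes H$, compatibly with the reduction. By Nakayama's lemma, cup product identifies the second with $R\otimes H'\otimes k_i$. The cup product is then an $R$-linear map
\[R\otimes H\otimes k_i\to R\otimes H'\otimes k_i\]
which is the identity on $R\otimes H'\otimes k_i$ and equals $(u,v)\mapsto u+c_iv$ modulo $\fm$.

The space $\fm^{t-1}/\fm^t$ has dimension $t$. So we can regard $\bar T$ as a subspace of $(\fm^{t-1}/\fm^t)\otimes H$ and lift it isomorphically to $T_0\subset\fm^{t-1}\otimes H$. Put $T=T_0\oplus(\fm^t\otimes H')$. The cup product is injective on $T\otimes k_i$ if and only if $(\bar T\otimes k_i)\cap N_i^t=0$. By \eqref{eq:star} on $Z''$ and \eqref{eq:lin}, $\Phi(c_2)\ne0$ implies $\Phi(c_1)\ne0$.
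\end{proof}

\section{Cross-ratios of cusps}\label{sec:cross}

We now construct the curves to which Proposition~\ref{prop:place} is applied. Fix a Galois cover $X'\to X$ of genus at least $2$ with at least three cusps. Let $\chi_0$ be a character of order $3$ of $X'$ ramified at exactly two cusps, and let $Y'\to X'$ be the associated cover. For a large prime $\ell_0$ let $X''\to X'$ be the maximal \'etale abelian cover of exponent $\ell_0$, with group $G_0$. It is Galois over $X$. Put
\[Y=X''\times_{X'}Y',\]
and let $\sigma$ generate the group of $\pi\colon Y\to X''$. We fix $\ell_0$ so that the following lemma holds.

\begin{lem}\label{lem:rigid}
For $\ell_0$ large, an automorphism of $X''_2$ or $Y_2$ which fixes all but at most three cusps is the identity.
\end{lem}

\begin{proof}
Let $C\to C'$ be $X_2''\to X_2'$ or $Y_2\to Y_2'$, and let $g_C,n_C$ be the genus and the number of cusps of $C$. The ratio $(g_C-1)/n_C$ does not depend on $\ell_0$. If a group $G$ of automorphisms fixes at least $n_C/2$ points, then
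\[2g_C-2\ge-2|G|+(|G|-1)n_C/2 .\]
So for $\ell_0$ large, $|G|\le b$ with $b$ independent of $\ell_0$. There are then at most $b$ automorphisms $\delta$ as in the statement, since $b+1$ of them would have at least $n_C-3(b+1)\ge n_C/2$ common fixed points.

The group $G_0$ permutes these automorphisms by conjugation, so it centralizes them once $\ell_0>b$. Thus $\delta$ descends to an automorphism $\delta'$ of $C'$ which fixes all cusps and acts trivially on the quotient $G_0$ of $\pi_1(C')$. In other words,
\[\Nm\circ(\delta'-1)\colon\Pic^0(C')\to\Pic^0(X_2')\]
kills the $\ell_0$-torsion. As $C'$ has finitely many automorphisms, this map is zero when $\ell_0$ is large. Since $\delta'$ has a fixed point, it is then an automorphism over $X_2'$. It fixes an unramified cusp, so it is trivial. Finally $\delta\in G_0$ has a fixed point, so $\delta=1$.
\end{proof}

Fix a cusp $x$ of $X''$ which is unramified in $Y$. Let $S$ be the set of cusps of $Y$ other than the three above $x$.

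\begin{lem}\label{lem:L}
There is a bundle $L=\kappa\psi(B)$ on $Y$ as in Proposition~\ref{prop:ineq}, with $B\le0$ on $S$, such that
\[h^0(Y_1,L)\ge1,\qquad h^0(Y_2,L(y))=1\ \text{ for all }y\in S,\]
and $r=-\chi(Y,L)$ satisfies $2\le r\le|S|-3$.
\end{lem}

\begin{proof}
Put $b=|G_0|$. The reduced ramification divisor $R$ of $\pi$ has degree $2b$, and $\kappa_Y=\pi^*\kappa(R)$. For an unramified character $\psi$ of $X''$ put
\[L=\pi^*(\kappa\psi(x))=\kappa_Y\psi(\pi^*x-R).\]
This bundle has a section by Riemann--Roch on $X''$. We have $r=2b-3$ and $|S|\ge5b-3$.

The sheaf $\pi_*\kappa_Y$ is the sum of the three bundles $\kappa L[\chi_0^j]$, each of Euler characteristic $0$. Also $\pi_*\sO=\sO\oplus L'\oplus L''$ with $\deg L'=\deg L''=-b$. By Lemma~\ref{lem:count}~(i), for large odd $m$ there is $\psi$ killed by $2^m+1$ with the following two properties on side $2$. First, all $\kappa L[\chi_0^j]\psi^{2^u}$ are acyclic; only $2m$ values of $u$ occur. Second, $\kappa\psi(x+x')L'$ and $\kappa\psi(x+x')L''$ have no sections, for every cusp $x'$.

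By the first property $\psi$ is admissible on $Y$. By the second, every section of $L(y)$ is $\sigma$-invariant. An invariant section with at most a simple pole at $y$, and no other pole, is regular. So it comes from $H^0(\kappa\psi(x))$, which has dimension $1$.
\end{proof}

From now on $J=\Pic^0(Y)$ and $g$ is the genus of $Y$. For a subset $E\subset S$ with $r$ elements, let $\Theta_E\subset J$ be the set of $\alpha$ for which $L(E)\alpha$ is not acyclic. It is a translate of the theta divisor. Let $\Omega$ be the complement of all the $\Theta_E$. For $\alpha\in\Omega$ the space $H^1(Y,L\alpha)$ has dimension $r$. Each $y\in S$ gives a vector $\xi_y$ in it, defined up to a scalar, which spans the kernel of the map to $H^1(Y,L(y)\alpha)$.

For $E\subset S$ with $r-2$ elements and distinct $a,b,c,d\in S\setminus E$, consider the cross-ratio
\[f(\alpha)=\frac{\det(\xi_E,\xi_a,\xi_c)\det(\xi_E,\xi_b,\xi_d)}{\det(\xi_E,\xi_a,\xi_d)\det(\xi_E,\xi_b,\xi_c)} .\]
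Each determinant is the canonical section of a determinant of cohomology. So $f$ is a rational function on $J$ with
\begin{equation}\label{eq:div}
\operatorname{div}f=\Theta_{Eac}+\Theta_{Ebd}-\Theta_{Ead}-\Theta_{Ebc}.
\end{equation}
There is no cancellation, because $\Theta_{Eac}$ is the translate of $\Theta_{Ead}$ by $d-c\ne0$, and similarly for the other pairs. Let $\sF$ be the finite set of these functions, indexed in the same way on both sides. For a finite group $\Gamma$ of unramified characters put
\[\Psi=\big(f(\,\cdot+\beta)\big)_{f\in\sF,\,\beta\in\Gamma}\colon J\dashrightarrow\A^e,\qquad e=|\sF|\cdot|\Gamma| .\]

\begin{prop}\label{prop:cross}
There is a group $\Gamma$ such that $\Psi_2$ is birational onto its image, and such that for every integer $d$ there is a finite group $\Gamma'$ of unramified characters with the following properties.
\begin{itemize}
\item[(i)] $\Gamma+(\Gamma'\setminus0)\subset\Omega$ on both sides.
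\item[(ii)] A polynomial of degree at most $d$ which vanishes on $\Psi_2(\Gamma'\setminus0)$ vanishes on the image of $\Psi_2$.
\item[(iii)] Some place from $k_1$ to $k_2$ maps $\Psi_1(\Gamma'\setminus0)$ onto $\Psi_2(\Gamma'\setminus0)$, after the coordinates of $\Psi_1$ are permuted by an automorphism of $\Gamma$.
\end{itemize}
\end{prop}

\begin{proof}
All choices are made on side $2$.

\emph{Choice of $\Gamma$.} A translation which preserves every $f\in\sF$ preserves $\Theta_{Eac}+\Theta_{Ebd}$ for all choices of the fourth cusp, and there are at least two choices. So it preserves $\Theta_{Eac}$ and is trivial. An invariant vector field which kills $f$ is tangent to $\Theta_{Eac}$, so it is zero, as the polarization is principal. (The component $\Theta_{Eac}$ is simple for at least one choice of the fourth cusp.) Hence, for a subscheme $z\subset J_2$ of length $2$, the set of $\beta$ such that $z+\beta\subset\Omega$ and all $f$ are constant on $z+\beta$ is not dense.

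The subschemes $z$ form a family of dimension $2g$. So for $(\beta_0,\dots,\beta_{2g})$ in a dense open subset of $J_2^{2g+1}$, the functions $f(\,\cdot+\beta_j)$ separate points and tangent vectors of $\bigcap_j(\Omega-\beta_j)$. By Lemma~\ref{lem:count}~(ii) there is $\Gamma$ of large prime order $\ell$ for which $\Psi_2$ is birational onto its image and such that, for $\beta\in\Gamma\setminus0$, all $u$ and all $y\in S$,
\[\kappa\beta\text{ and }\kappa\psi^{2^u}\beta\text{ are acyclic},\qquad H^0(L(y)\beta)=0 .\]
Let $Z\to Y$ be the cover defined by $\Gamma$, and let $\gamma$ generate its group.

\emph{Choice of a divisor on $Z$.} Write $S=\{y_1,\dots,y_s\}$, and let $F_j\subset Z$ be the fibre over $y_j$. We have $h^0(Z_2,L(F_j))=1$. Choose $\alpha_0\in J_2$ with $H^0(Z_2,L(F_j)\alpha_0)=0$ for all $j$. Then the vectors $\xi_z$, for $z\in F_j$, are independent both in $H^1(Z_2,L)$ and in $H^1(Z_2,L\alpha_0)$.

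Each $F_j$ contains $\lfloor\ell/(2s+1)\rfloor$ disjoint strings $\{z,\gamma z,\dots,\gamma^{2s}z\}$. A subspace of dimension $w$ meets at most $w$ of their spans nontrivially. As $\ell$ is large, we can successively choose $z_j\in F_j$ so that the points of $I=\sum_j\sum_{l=0}^{2s}\gamma^lz_j$ give independent vectors in both spaces. That is,
\[h^0(Z_2,L(I))=1,\qquad H^0(Z_2,L(I)\alpha_0)=0 .\]
Put $A=\sum_j(z_j+\gamma^jz_j)$. Then $A$ and $\gamma^jA$ lie in $I$, and their only common point is $\gamma^jz_j$.

\emph{Choice of $\Gamma'$.} By Lemma~\ref{lem:count}~(ii) there is $\Gamma'$ of prime order greater than $\ell$ such that, for all $\beta'\in\Gamma'\setminus0$, all $\alpha\in\beta'+\Gamma$ and all $u$,
\[\alpha\in\Omega,\qquad\kappa\alpha\text{ and }\kappa\psi^{2^u}\alpha\text{ are acyclic},\qquad H^0(Z_2,L(I)\beta')=0 .\]
The same lemma lets us require (ii), since a space of functions of dimension $w$ injects into its values at a general $w$-tuple of points. Let $Z'\to Z$ be the cover defined by $\Gamma'$.

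Proposition~\ref{prop:place} applies to $L(A)$ and $Z'\to Z$. The coefficients are in the allowed range because $B\le0$ on $S$. Condition (a) holds by construction, and (b) follows from \eqref{eq:frob}. By \eqref{eq:frob} again, the image of $H^1(Z_2,\F_2)\otimes k_2$ in $H^1(Z_2,L)$ contains $\bigoplus_{\beta\ne0}H^1(Y_2,L\beta)$. So the rank in (c) is at least $r(\ell-1)-2s\ge2$. We take the place given by that proposition.

\emph{Reduction of the cross-ratios.} By (b) and the injectivity of $\phi^*$, we have $H\otimes k_i=H^1(Z_i',\sO)^{\rm new}$ on both sides. For an effective divisor $D$ supported on the cusps of $Z$, let $N_i(D)$ be the kernel of the surjection $H\otimes k_i\to H^1(Z_i',L(D))^{\rm new}$. For $D\le A$ its dimension does not depend on $i$, because $H^0(Z_i',L(D))$ has no new part.

We know that $N_1(A)$ reduces to $N_2(A)$. As $\gamma$ acts on $H$, also $N_1(\gamma^jA)$ reduces to $N_2(\gamma^jA)$. The points of $I$ are independent on side $2$, so
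\[N_2(A)\cap N_2(\gamma^jA)=N_2(\gamma^jz_j).\]
The reduction of $N_1(\gamma^jz_j)$ is contained in this space, hence equal to it by dimension. Intersecting for two values of $j$, we see in the same way that $N_1(0)$ reduces to $N_2(0)$. So the line $N_1(\gamma^jz_j)/N_1(0)$ reduces to the corresponding line on side $2$, inside
\[(H\otimes k_i)/N_i(0)=\bigoplus_{\alpha\in\Gamma+(\Gamma'\setminus0)}H^1(Y_i,L\alpha).\]
The projection of this line to the summand of $\alpha$ is spanned by $\xi_{y_j}$.

The summands are cut out by idempotents with coefficients in $\bar\F_2$, and the place induces an automorphism of $\bar\F_2$. So there is an integer $t$, prime to $|\Gamma||\Gamma'|$, such that the configuration $(\xi_y)_{y\in S}$ at $\alpha$ on side $1$ reduces to the configuration at $t\alpha$ on side $2$. All determinants are nonzero on side $2$. This gives (i), and shows that $f_1(\alpha)$ reduces to $f_2(t\alpha)$ for all $f\in\sF$, which is (iii).
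\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:isom}}\label{sec:proof}

We keep the notation of Section~\ref{sec:cross}. The polar divisor of each coordinate of $\Psi$ is algebraically equivalent to twice a principal polarization. So for any map of this form, over any field, the degree of the closure of the image in $\mathbb P^e$ is bounded by some $d$ depending only on $g$ and $e$. We apply Proposition~\ref{prop:cross} with this $d$, and permute the coordinates of $\Psi_1$ as in (iii).

Let $R_0\subset k_1$ be the $\F_2$-algebra generated by the coordinates of the points of $\Psi_1(\Gamma'\setminus0)$. The place gives a homomorphism $R_0\to k_2$. Choose a finitely generated algebra $R_0\subset R\subset k_1$ over which the tower $Y_1\to X_1''\to X_1$ spreads out smoothly, together with its groups, its cusps, $L$, $\Gamma$, $\Gamma'$ and property (i). The map $\Spec(R\otimes k_2)\to\Spec(R_0\otimes k_2)$ has dense image. Take a curve through the given closed point whose generic point is in the image, or the point itself if it lies in the image. After a finite extension, normalization and completion we obtain $\sO=k_2[[t]]$, with fraction field $K$, and a homomorphism $R\to K$ which maps $R_0$ into $\sO$ and lifts $R_0\to k_2$.

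We denote the resulting objects by $U_K,Y_K,J_K,\Psi_K$. The point $[U_K]$ lies in the closure of $[U_1]$. We freely replace $K$ by finite extensions.

\begin{claim}\label{claim:good}
The abelian variety $J_K$ has good reduction $J_0$. There is a finite surjective morphism $h\colon J_0\to J_2$ such that $f_K$ reduces to $h^*f_2$ for every $f\in\sF$.
\end{claim}

\begin{proof}
Let $W\subset\A^e_\sO$ be the closure of the image of $\Psi_K$. Its special fibre contains $\Psi_2(\Gamma'\setminus0)$. It is equidimensional of degree at most $d$, so it is set-theoretically defined by polynomials of degree at most $d$. By (ii) it contains the image of $\Psi_2$. Hence $\Psi_K$ is generically finite, and one component of the special fibre is birational to $J_2$ by $\Psi_2$.

Normalize $W$ in the function field of $J_K$. After a finite extension of $K$, the normalization is smooth at the generic points of its special fibre \cite[Tag 09IL]{Stacks}. So there is a smooth $\sO$-scheme $\sU$ whose generic fibre is open in $J_K$ and whose special fibre $\sU_0$ is irreducible, with a generically finite dominant map $\sU_0\dashrightarrow J_2$. This map pulls $f_2$ back to the reduction of $f_K$. As $J_2$ contains no rational curves, $\sU_0$ is not ruled.

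The scheme $\sU$ maps birationally to the N\'eron model of $J_K$. By Abhyankar's theorem \cite[Theorem VI.1.2]{Kol96}, a divisor contracted by a birational morphism to a regular scheme is ruled. So $\sU_0$ is birational to a component of the special fibre of the N\'eron model. That fibre therefore has no linear part, and $J_K$ has good reduction. The rational map $J_0\dashrightarrow J_2$ extends to a morphism, which is a translate of an isogeny.
\end{proof}

\begin{claim}\label{claim:torelli}
The curve $Y_K$ has good reduction $Y_0$. There is an isomorphism $\iota\colon Y_0\to Y_2$ which sends the reduction $\bar y$ of $y$ to $y$, for all $y\in S$.
\end{claim}

\begin{proof}
Let $\bar\Theta_E\subset J_0$ be the specialization of $\Theta_E\subset J_K$. It is an effective divisor defining a principal polarization. There is no cancellation in \eqref{eq:div} on $J_2$, and $h$ is finite. So Claim~\ref{claim:good} gives
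\[h^*(\Theta_{Eac}+\Theta_{Ebd})\le\bar\Theta_{Eac}+\bar\Theta_{Ebd}.\]
Both sides are ample, with top self-intersections $\deg(h)\,2^gg!$ and $2^gg!$. Hence $h$ is an isomorphism and equality holds. The left side is a sum of two prime divisors, so $\bar\Theta_{Eac}$ is one of them. Varying the cusp $d$, we get $\bar\Theta_{Eac}=h^*\Theta_{Eac}$.

As $J_K$ has good reduction, the stable reduction $Y_0$ of $Y_K$ is of compact type. Its theta divisor is irreducible, so $Y_0$ is smooth. The linear part $h_0$ of $h$ preserves the polarizations. By Torelli's theorem \cite[Theorem 12.1]{Mil86}, $h_0=\pm\iota_*$ for an isomorphism $\iota\colon Y_0\to Y_2$.

Comparing two sets of $r$ cusps which differ in one element gives $h_0(\bar a-\bar b)=a-b$ for all $a,b\in S$. Thus $\iota\bar a-\iota\bar b\sim\pm(a-b)$. The curve $Y_2$ has automorphisms of odd order without fixed points, so it is not hyperelliptic. The minus sign would therefore give $\iota\bar a=b$ for every $b\ne a$ in $S$, which is absurd. The plus sign gives $\iota\bar a=a$.
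\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify $Y_0$ with $Y_2$ by $\iota$. The automorphism $\sigma$ of $Y_K$ extends to the smooth model. Its reduction agrees on $S$ with the automorphism $\sigma$ of $Y_2$, so the two are equal by Lemma~\ref{lem:rigid}. The quotient is a smooth model of $X_K''$ with special fibre $X_2''$, in which every cusp other than $x$ reduces to the corresponding cusp.

The Galois group $G$ of $X''\to X$ acts on this model. The reduction of an element of $G$ and its given action on $X_2''$ agree on all but at most two cusps. By Lemma~\ref{lem:rigid} they are equal. By equivariance, $x$ also reduces to $x$.

As $G$ acts faithfully on the special fibre, the quotient by $G$ is a normal model of $X_K$ whose special fibre is reduced and birational to $X_2$. Its arithmetic genus is the genus of $X_2$, so it is $X_2$. The cusps of $X_K$ reduce bijectively to those of $X_2$. Hence $[U_2]$ lies in the closure of $[U_K]$, and so in the closure of $[U_1]$.
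\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:isom}]
Suppose that the groups are isomorphic. By \cite[Theorem 0.1]{Tam03} the curves have the same type. By Theorem~\ref{thm:main}, each of $[U_1]$ and $[U_2]$ is in the closure of the other, so they are equal. Let $k_0$ be an algebraic closure of the residue field of this point. Then $U_1$ and $U_2$ are base changes of one curve over $k_0$ along two embeddings $k_0\to k$. As $k_0$ has finite transcendence degree over $\F_2$, these embeddings differ by an automorphism of $k$. So $U_1\cong U_2$ as schemes. The converse is clear.
\end{proof}

\section{Remarks}\label{sec:rmk}

\subsection{Odd characteristic}
In characteristic $p$ the bundle $F_*\sO/\sO$ has rank $p-1$. With $\deg(C'/C)=s>1$, the determinant identity in the proof of Proposition~\ref{prop:fm} calls for a Heisenberg cover of level $(p-1)s$. Claim~\ref{claim:minor} uses that Frobenius preserves its central character up to inversion, that is, $p\equiv\pm1\bmod(p-1)s$. This fails for $p\ge5$. For $p=3$ it holds with $s=2$, but we have not proved that general bundles $A$ exist in that case.

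\subsection{Projective curves}
The cusps enter through \eqref{eq:carry}, which changes the determinant at isolated steps of a Frobenius orbit. For an unramified character the determinant is a torsion point, and one step determines all the others. So our argument gives no analog of Proposition~\ref{prop:ineq} when $n=0$.

\end{document}
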